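# Discrete Spectrum and Convergent Operator Product Expansion at a Nontrivial Fixed Point in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for small $\epsilon>0$, the scaling limits of the weakly coupled critical $\phi^4$ ferromagnet on $\mathbb Z^3$ with couplings $|x|^{-(9+\epsilon)/2}$ have a complete set of local fields. The scaling dimensions form a discrete set with finite multiplicities, and Wilson's operator product expansion converges in every correlation function. The limits are conformally invariant and reflection positive, and $\phi^2$ has anomalous dimension $\epsilon/3+O(\epsilon^{3/2})$.

AMS subject classification: 81T08; 81T17; 81T40; 82B27; 82B28

## 1. Introduction

Wilson gave two descriptions of a critical point. In one, it is a fixed point of the renormalization group (RG) [WK]. In the other, it is a discrete list of local fields, each with a scaling dimension, such that a product of fields can be expanded as a sum of single fields [W]. This is the operator product expansion (OPE). Together with conformal invariance and unitarity, a convergent OPE is the basic hypothesis of the conformal bootstrap. See [R] for these axioms and for the lack of mathematical results about them in dimension three.

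The rigorous study of a nontrivial fixed point goes through several stages. The first is its *existence*, obtained for hierarchical models in [BS] and for Euclidean ones in [BDH, BMS]. The model of Brydges, Mitter and Scoppola is the $\phi^4$ theory on $\mathbb R^3$ with propagator $(-\nabla^2)^{-(3+\epsilon)/4}$. The second stage is the *global phase portrait*. Abdesselam [A1] constructed a complete trajectory from the Gaussian fixed point to the one of [BMS].

The third stage is the *field content* of the fixed point. The last section of [A1] asks for the scaling limit, for composite fields, for a proof that $\phi^2$ has an anomalous dimension, and finally for the OPE. These questions were developed into a program in [A2]. They are the subject of this article.

We regularize the model on the lattice, where it becomes the ferromagnet with formal weight
$$\exp\Big(\tfrac12\sum_{x\ne y}\frac{c_\alpha\,\phi_x\phi_y}{|x-y|^{3+\alpha}}-\sum_x\big(\lambda\phi_x^4+\tfrac12\mu\phi_x^2\big)\Big),\qquad \alpha=\frac{3+\epsilon}2 .$$
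The precise statements are Theorem 8.1 and Corollary 8.2. Informally, they say the following.

**Main result.** *For $\epsilon$ and then $\lambda$ small enough, and a suitable critical $\mu$, the rescaled fields are tight. Every limit point is a reflection positive, Möbius invariant random field of dimension $\Delta=(3-\epsilon)/4$. Its dilatation operator has discrete spectrum with finite multiplicities, and each eigenvector defines a local field. The OPE of any number of these fields converges absolutely whenever a sphere separates them from the remaining insertions. After the identity, the first field in the OPE of $\phi$ with itself is a scalar primary of dimension*
$$2\Delta+\frac\epsilon3+O(\epsilon^{3/2}).$$

We know of no earlier proof of a convergent OPE at a non-Gaussian $\phi^4$ fixed point on $\mathbb R^3$. The closest results are these.

- For a similar lattice model, Slade [Sl] computed thermodynamic exponents, and Lohmann, Slade and Wallace [LSW] found the decay of the critical two-point function.
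- The field $\phi^2$ and its anomalous dimension were constructed for a hierarchical model in [ACG], and for a nonunitary fermionic model in [GMRS].
- Conformal invariance was derived to all orders in $\epsilon$ in [PRRZ]. We need it nonperturbatively, so we prove it, but it is a prerequisite here and not the goal.
- Convergence of the OPE is known at each order of perturbation theory for $\phi^4_4$ [HK]. In a conformal theory it follows from Hilbert space arguments once a complete set of local fields is postulated [M, PRER]. Our main task is to prove this postulate.

We do not prove that the limit point is unique, and we do not translate it into the polymer coordinates of [BMS].

The main difficulty is that the field content involves all the irrelevant directions, so the linearized RG must be controlled to arbitrary depth at a fixed $\epsilon$. We use a flow equation of Polchinski's type [P] in which the range of the interaction is cut off, as Hutchcroft does for percolation [Hu]. Every intermediate model is then a ferromagnet. The signs of the Ursell functions close the flow equations, and the Ding–Song–Sun inequality controls large fields. That inequality was combined with the Polchinski flow in [BD]; see [BBD] for the stochastic representation of the flow.

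The key estimate, Proposition 5.2, is a Lasota–Yorke inequality in the sense of [He] with an arbitrarily small contraction factor. It is used twice. It gives conformal invariance, by the mechanism proposed in [DTW]. It also shows that, modulo finitely many observables, everything decays faster than any given power. Reflection positivity turns this into a discrete spectrum.

## 2. The general setting

### 2.1. The model

Throughout, $\alpha=(3+\epsilon)/2$ and $\Delta=(3-\epsilon)/4$, so that $\alpha=3-2\Delta$. The RG time is $t$, the scale is $\ell=e^t$, and a prime denotes $d/dt$. We put $\langle x\rangle=1+|x|$. Constants do not depend on $\epsilon$ or $t$ unless we say so. Test functions are dilated by
$$v_r=r^{\Delta-3}v(\cdot/r).$$

Let $p_u$ be the heat kernel with Fourier transform $e^{-u|q|^2}$, and let
$$k_t=\alpha\ell^{-\alpha}p_{3\ell^2},\qquad\text{so that}\qquad\int_{\mathbb R}k_t(x)\,dt=c_\alpha|x|^{-3-\alpha}.$$
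For $x\in\mathbb Z^3$ and $t\ge0$ put
$$\kappa_t(x)=k_t(x)+1_{t\le1}1_{x\ne0}\int_{-\infty}^0k_s(x)\,ds,\qquad J_t=\int_0^t\kappa_s\,ds .$$
Let $\langle\cdot\rangle_t$ be the expectation, in a box with free boundary conditions, for the weight
$$\exp\Big(\tfrac12\sum_{x,y}J_t(x-y)\phi_x\phi_y-\sum_x(\lambda\phi_x^4+\tfrac12\mu\phi_x^2)\Big).$$
At $t=0$ this is a product measure. At $t=\infty$ it is the model of the introduction, up to a shift of $\mu$.

We write $W_t(h)=\log\langle e^{\phi(h)}\rangle_t$, and $\langle\cdot\rangle_{t,h}$ for the measure tilted by $e^{\phi(h)}$. Semicolons denote joint cumulants. The Ursell functions are $U_n(x_1,\dots,x_n)=\langle\phi_{x_1};\dots;\phi_{x_n}\rangle_t$, and $G=U_2$.

### 2.2. Correlation inequalities

The following hold in finite volume for nonnegative pair couplings, with repeated points allowed. They pass from Ising to $\phi^4$ spins by [SG].

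**(I1)** Monomials in $\phi$ have nonnegative expectations and covariances [GJ]. Moreover [Ne],
$$\langle\phi_y\phi_{x_1}\cdots\phi_{x_n}\rangle\le\sum_iG(y,x_i)\Big\langle\prod_{j\ne i}\phi_{x_j}\Big\rangle .$$

**(I2)** For even $n$, both $U_n$ [Sh] and $\langle\phi_y\phi_z;\phi_{x_1};\dots;\phi_{x_n}\rangle$ [CJN] have the sign $(-1)^{n/2-1}$.

**(I3)** For every real $h$, one has $0\le\langle\phi_x;\phi_y\rangle_{t,h}\le G_t(x,y)$. The lower bound is the FKG inequality. The upper bound is from [DSS]; see also [ABBD].

### 2.3. The flow equation

Let subscripts on $W$ denote derivatives in $h$. Up to a term independent of $h$,
$$\partial_tW=Q_{\kappa_t}(W),\qquad Q_k(W)=\tfrac12\sum_{y,z}k(y,z)\,(W_{yz}+W_yW_z).\tag{2.1}$$
Differentiate at $h=0$ and use (I2). For $X=(x_1,\dots,x_n)$ this gives
$$\partial_t|U_n(X)|=\tfrac12\sum_{y,z}\kappa_t(y-z)\Big[\sum_{I\subset X}|U(I,y)||U(X\setminus I,z)|-|U_{n+2}(X,y,z)|\Big].\tag{2.2}$$
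The bracket equals $|\langle\phi_y\phi_z;\phi_{x_1};\dots;\phi_{x_n}\rangle|$, so it is nonnegative. We call its two parts the *tree* and *loop* terms. Dropping the loop term gives a closed system of upper bounds.

Infinite volume limits are taken by monotonicity. Put
$$u_n=\sum_{x_2,\dots,x_n}|U_n(0,x_2,\dots,x_n)|,\qquad\chi=u_2 .$$
By the case $n=2$ of (2.2), adding a coupling $\kappa\ge0$ replaces $G$ by at most $\sum_{j\ge0}G(\kappa G)^j$. This applies also to a decrease of $\mu$. Hence the set of $(t,\mu)$ with $\chi<\infty$ is open, $\chi$ is continuous there, and $G$ has finite moments of all orders. By the tree bounds, the same is true of the $u_n$ and $U_n$, and (2.2) holds in infinite volume.

## 3. Elementary estimates on the running coupling

### 3.1. Tuning the mass

Let $\sigma=\sum_x\kappa_t(x)$ and $\rho=\int_t^\infty\sigma$. Both are comparable to $\ell^{-\alpha}$, and $\sigma/\rho\to\alpha$ as $t\to\infty$. Define
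$$\bar\chi=\chi\rho,\qquad g_n=\ell^{3-n\Delta}u_n/\chi^n,\qquad g=g_4 .$$

**Lemma 3.1.** *Let $\delta$ be small and $\epsilon\le\delta$. For all sufficiently small $\lambda>0$ there are $\mu(\lambda)$ and $t_*\in(0,\infty]$ such that $g<\delta$ on $[0,t_*)$, and $g(t_*)=\delta$ if $t_*<\infty$. On $[0,t_*)$,*
$$|\bar\chi-1|\le Cg,\qquad|g'/g-\epsilon|\le Cg,\qquad g_n\le C_ng^{n/2-1},\tag{3.1}$$
$$\sum_x|x|^jG(0,x)\le C_j\ell^j\chi,\qquad\sum_{X:\,x_1=0}(\operatorname{diam}X)^2|U_4(X)|\le C\ell^2u_4 .\tag{3.2}$$
*The constants do not depend on $\delta$, and $t_*\to\infty$ as $\lambda\to0$.*

*Proof.* Summing (2.2) gives $\chi'=\sigma\chi^2-\Lambda_2$ and, for $n\ge4$,
$$u_n'=n\sigma\chi u_n+\sigma\sum c_{ij}u_iu_j-\Lambda_n .$$
The sum is over $i,j\ge4$ with $i+j=n+2$, and the loop terms satisfy $0\le\Lambda_n\le C\ell^{-3-\alpha}u_{n+2}$. While $|\bar\chi-1|\le\frac12$, it follows that
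$$\bar\chi'=\frac\sigma\rho\bar\chi(\bar\chi-1)+O(g),\qquad g'=\epsilon g+O(g^2+g_6),$$
$$g_n'\le(3-n\Delta+Cng)g_n+C_n\sum g_ig_j .$$

Take $\mu\in[\frac34\rho_0,\frac54\rho_0]$. At $t=0$, Laplace's method gives $\bar\chi=\rho_0/\mu+O(\lambda)$, $g\asymp\lambda$ and $g_n=O(\lambda^{n/2-1})$. While $g\le\delta$, the ratio $y=g_6/g^2$ obeys $y'\le(-1+Cgy)y+C$, so it stays bounded. This gives the second estimate in (3.1). The third follows by induction on $n$, because $3-n\Delta+Cn\delta\le-1$ for $n\ge6$.

Choose $C_0$ large and then $\delta$ small. The equations above show that $|\bar\chi-1|/g$ is increasing whenever $C_0g\le|\bar\chi-1|\le\frac12$ and $g\le\delta$. Let $I_\pm$ be the set of $\mu$ for which $\pm(\bar\chi-1)>C_0g$ at some time up to which $g<\delta$ and $|\bar\chi-1|<\frac12$. These two sets are open and disjoint, and each contains an endpoint of our interval. Any $\mu$ outside their union satisfies (3.1) until $g$ reaches $\delta$. This takes a time tending to infinity as $\lambda\to0$, since $g'/g$ is bounded.

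For (3.2) we drop the loop term. The kernels are symmetric, so second moments add under convolution. The ratio $y=\sum|x|^2G/(\ell^2\chi)$ therefore obeys
$$y'\le(\sigma\chi-2+Cg)y+C ,$$
and $\sigma\chi\le\frac74$ after a bounded time. For $j\ge3$ the rate is $\sigma\chi-j+Cg$, and the source involves only lower moments. For $U_4$, use the weight $\sum_{i<j}|x_i-x_j|^2$. The corresponding ratio obeys $y'\le(-2+Cg)y+C$. ∎

### 3.2. Continuum trajectories

A *bump at $x$ on scale $\ell$* is a function $e_\ell$ with $|e(y)|\le Ce^{-c|y-x|^2}$.

**Lemma 3.2.** *Let $n\ge2$ and suppose $G_t(|e_i|,|e_i|)\le C$ for $1\le i\le n$. Then, for every real $h$,*
$$|\langle\phi(e_1);\dots;\phi(e_n)\rangle_{t,h}|\le C_n\,G_t(|e_1|,|e_2|)^{1/2}.$$
*For bumps at $x_1,\dots,x_n$ on scale $\ell$, this cumulant is at most $C_{n,m}\langle\operatorname{diam}\{x_i\}\rangle^{-m}$ for every $m$. Also $|\langle\phi(e)\rangle_{t,h}|\le G_t(|e|,|h|)$.*

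*Proof.* By (I3), the function $s\mapsto W_t(h+\sum s_ie_i)$ has bounded Hessian on all of $\mathbb R^n$. The centered variables $\phi(e_i)$ are thus uniformly sub-Gaussian under every tilt, and all derivatives of order at least two are bounded.

The derivative $\Phi=\partial_1\partial_2W_t$ is bounded by $G_t(|e_1|,|e_2|)$. Apply Kolmogorov's inequality $\|\nabla^j\Phi\|_\infty^2\le C\|\Phi\|_\infty\|\nabla^{2j}\Phi\|_\infty$ with $j=n-2$. For bumps, let $x_1,x_2$ realize the diameter and use (3.2). The last claim follows by integrating (I3) from $h=0$. ∎

Fix $\epsilon$. Take a sequence of models from Lemma 3.1 and times $t_n\to\infty$ with $t_n\le t_*$. Consider the field $v\mapsto\phi(v_{e^{t_n}})$ under $\langle\cdot\rangle_{t_n+t}$. This change of variables turns $k_{t_n+t}$ into $k_t$.

The rescaled Ursell functions are locally bounded measures, and they are equicontinuous in $t$ by (2.2). Along a subsequence they converge for all $t\le0$, and for all real $t$ if $t_*=\infty$. By (I1) the fields converge in law to translation invariant measures $\nu_t$ on $\mathcal S'(\mathbb R^3)$.

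We call $(\nu_t)$, or its image under an element of $O(3)$, a *trajectory*. By (3.2), $\chi$ and $u_4$ converge. By Lemma 3.2 and dominated convergence, the flow equations pass to the limit. All the preceding estimates thus hold for trajectories, with integrals in place of sums and with $\kappa_t=k_t$, $\sigma=\alpha\ell^{-\alpha}$, $\rho=\ell^{-\alpha}$.

### 3.3. The one-loop equation

The Gaussian solution of the flow has covariance $C_t$, where
$$\hat C_t(q)^{-1}=\ell^{-\alpha}+\int_{-\infty}^t\big(\hat k_s(0)-\hat k_s(q)\big)\,ds .$$
It is the resolvent of a Lévy process, hence a positive measure. It satisfies $\hat C'=\hat k\hat C^2$ and $\hat C_t(q)=\ell^\alpha\hat C_0(\ell q)$. Write $\int_q=\int d^3q/(2\pi)^3$ and put
$$b=\int_q\hat k_0\hat C_0^3\asymp1,\qquad\gamma=u_4/\chi^4=\ell^{-\epsilon}g .$$

**Lemma 3.3.** *On any trajectory, uniformly in the momenta,*
$$\hat G=\hat C+O(g\ell^\alpha),\qquad\hat U_4(q)=-u_4\Big[\prod_i\hat C_0(\ell q_i)+O(g^{1/2})\Big].\tag{3.3}$$
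*Moreover,*
$$g'=\epsilon g-3bg^2+O(g^{5/2}).\tag{3.4}$$

*Proof.* For $s\le t$, (3.1) gives $|\log(g_s/g_t)|\le(t-s)/10$ and $\gamma_s/\gamma_t=1+O(g_te^{(t-s)/5})$.

*Two points.* Write $\hat G'=\hat k\hat G^2-\Lambda(q)$. By (3.2),
$$\Lambda(q)=O(g\ell^\alpha),\qquad\Lambda(q)-\Lambda(0)=O(g\ell^{\alpha+2}|q|^2).$$
While $\ell|q|\le c$ we have $\hat G(q)\ge\chi/2$, and $\Sigma=1/\hat G-1/\hat C$ satisfies
$$(\Sigma(q)-\Sigma(0))'=O(g\ell^{2-\alpha}|q|^2).$$
This difference vanishes at $t=-\infty$, and $\Sigma(0)=O(g\ell^{-\alpha})$ by (3.1). The first estimate follows for $\ell|q|\le c$.

For later times, apply Gronwall's lemma to $(\hat G-\hat C)'=\hat k(\hat G+\hat C)(\hat G-\hat C)-\Lambda$. The coefficient has bounded time integral, by the Gaussian decay of $\hat k$.

*Four points.* Let $|q|=\max|q_i|$. The ratio $R=\hat U_4(q)/\hat U_4(0)$ satisfies
$$R'=\sum_i\big(\hat k\hat C(q_i)-\alpha\big)R+O(g),\qquad|R-1|\le C\ell|q|.\tag{3.5}$$
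The product $\prod\hat C_0(\ell q_i)$ satisfies the same relations without the $O(g)$ term. The coefficient is nonpositive, and it is at most $-1$ once $\ell|q|\ge1$.

Let $s=\min(t,-\log|q|)$. At time $s-\log(1/g_s)$ the difference of the two functions is $O(g_s)$. At time $s$ it is therefore $O(g_s^{1/2})$. After that it is damped at rate one. This proves (3.3).

*Six points.* In the equation for $\hat U_6$, drop the loop term and substitute (3.3). The error is $O(g^{5/2}\ell^{15-6\Delta})$. We have $\hat C_t/\hat C_s\le e^{\alpha(t-s)}$, and $15-6\Delta$ exceeds $6\alpha$ by $6\Delta-3>1$. Duhamel's formula from $-\infty$ therefore gives
$$\hat U_6=\gamma^2\prod_{i=1}^6\hat C(q_i)\sum\hat C(q_i+q_j+q_k)+O(g^{5/2}\ell^{15-6\Delta}),$$
where the sum is over the ten splittings into two triples.

At the momenta $(0,0,0,0,q,-q)$ this sum equals $4\hat C(0)+6\hat C(q)$. Up to errors $O(g^{3/2})$, we obtain
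$$\frac{\Lambda_2}\chi=\frac\gamma2\hat C(0)\int_q\hat k\hat C^2,\qquad\frac{\Lambda_4}{u_4}=2\gamma\hat C(0)\int_q\hat k\hat C^2+3\gamma\int_q\hat k\hat C^3.\tag{3.6}$$
Hence $\gamma'/\gamma=4\Lambda_2/\chi-\Lambda_4/u_4=-3bg+O(g^{3/2})$. ∎

**Corollary 3.4.** *Fix $\delta$ small. If $\epsilon$ and then $\lambda$ are small enough, then $t_*=\infty$. Every trajectory obtained from this single lattice model satisfies, for all real $t$,*
$$g=\frac\epsilon{3b}+O(\epsilon^{3/2}).\tag{3.7}$$

*Proof.* Suppose $t_*<\infty$ along a sequence $\lambda\to0$, and take $t_n=t_*$. The resulting trajectory has $g\le\delta=g(0)$ for $t\le0$. But (3.4) makes $g'$ negative near $t=0$, a contradiction.

For a single model, (3.1) gives $\liminf g\ge c\epsilon$, so its trajectories satisfy $c\epsilon\le g\le\delta$ for all $t$. If (3.7) failed with a large constant, then (3.4), followed backward in time, would drive $g$ out of this interval. ∎

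From now on all trajectories are of this kind.

## 4. Functional spaces and the linearized RG map

Let $H$ be convolution with $p_1$, and put $S_tf=(Hf)_\ell$ and $\psi_t(x)=\phi(S_t\delta_x)$. At time $t$ we regard functionals of $h$ as functionals of $f$, through $h=S_tf$. We write $F^{(j)}(f;x_1,\dots,x_j)$ for the kernel of the $j$-th derivative in $f$.

Thus $W_t^{(j)}$ is a tilted cumulant of $\psi_t$. By Lemma 3.2 these kernels extend from compactly supported $f$ to all of
$$\mathcal E=L^2(\langle x\rangle^{-4}dx).$$
Our large field regulator is
$$\Omega_y(f)=\int e^{|f(x)|}\langle x-y\rangle^{-4}dx,\qquad\Omega=\Omega_0 .$$
It is bounded below, and its sublevel sets are convex and bounded in $\mathcal E$.

Fix integers $N,m$ and a number $\varrho\in(0,1]$. Consider families of symmetric kernels $F^{(j)}$, $j\le N$, which are continuous in $(f,x)$ on each sublevel set of $\Omega$, and such that $F^{(j+1)}$ is the derivative of $F^{(j)}$ along segments. With $d(x)=\operatorname{diam}\{0,x_1,\dots,x_j\}$, put
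$$\|F\|_j=\sup_{f,x}\frac{\langle d(x)\rangle^m|F^{(j)}(f;x)|}{\Omega(f)},\qquad\|F\|=\max_j\varrho^j\|F\|_j .$$
We use two Banach spaces of such families.

- The *local* space $\mathcal B_{\rm loc}$ has $0\le j\le N$.
- The *invariant* space $\mathcal B_{\rm inv}$ has $1\le j\le N$. Its kernels are translation covariant, and the supremum is restricted to $x_1=0$.

In both cases $|F|_K$ denotes the supremum of $|F^{(j)}(f;x)|$ over $j<N$, $\Omega(f)\le K$ and $d(x)\le K$.

In the variable $h$, the linearized flow equation is
$$\partial_tF=\tfrac12\iint k_t(y-z)\,(F_{yz}+2\bar W_yF_z)\,dy\,dz.\tag{4.1}$$
It is understood modulo constants in the invariant case. We shall meet three kinds of solutions.

1. $F_t=\langle A\rangle_{t,h}$ with $\bar W=W$, where $A$ is a polynomial in fields $\phi(v)$ with $v\in C_c^\infty$.
2. The difference $F=W-\tilde W$ of two trajectories, with $\bar W=\frac12(W+\tilde W)$.
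3. The Ward functional of Section 6.3, with $\bar W=W$.

In case 1, each kernel is a sum of products of cumulants, and every factor contains one of the $\phi(v)$. Lemma 3.2 shows that $F_t\in\mathcal B_{\rm loc}$ for all $N$ and $m$. In case 2 it shows that $F_t$ is bounded in $\mathcal B_{\rm inv}$, uniformly in $t$.

For $u\le u'$ let $Z_{u,u'}f=(p_{1-r^{-2}}*f)_r$ with $r=e^{u'-u}$. Then $S_uZ_{u,u'}=S_{u'}$. Let $\zeta$ be a Wiener process with spatial covariance $\alpha p_1$. For $u\le t$, solve
$$X_u=Z_{u,t}f+\alpha\int_u^tZ_{u,u'}H\,\bar W^{(1)}_{u'}(X_{u'})\,du'+n_u,\qquad n_u=\int_u^tZ_{u,u'}\,d\zeta_{u'}.\tag{4.2}$$
The drift is Lipschitz on $\mathcal E$ by (I3), so there is a unique pathwise solution.

Define $T_{t,s}F(f)=\mathbb E\,F(X_s)$. On kernels, and by definition in the invariant case,
$$(T_{t,s}F)^{(j)}(f;x)=\mathbb E\sum_\pi\int F^{(|\pi|)}(X_s;y)\prod_{B\in\pi}X_s^{(|B|)}(f;y_B;x_B)\,dy.\tag{4.3}$$
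Here $\pi$ runs over the partitions of $\{1,\dots,j\}$, and there is one point $y_B$ for each block.

**Lemma 4.1.** *The three kinds of solutions satisfy $F_t=T_{t,s}F_s$ for $s<t$.*

*Proof.* As $u$ decreases, $h_u=S_uX_u$ is a diffusion with drift $k_u*\nabla\bar W_u(h_u)$ and noise covariance $k_u$. Write $h_u=S_s(Z_{s,u}X_u)$. This realizes it on $\mathcal E$, with Lipschitz drift and trace class noise.

By Lemma 3.2, our functionals are smooth on $\mathcal E$ with polynomially bounded derivatives. Itô's formula and (4.1) show that $F_u(h_u)$ is a backward martingale.

In the invariant case, apply the same computation to $\int F_u^{(1)}(X_u;y)X^{(1)}_u(y;x)\,dy$, using the once differentiated equation. The integral converges by the decay of $X^{(1)}$ proved in Lemma 5.1. ∎

## 5. The estimates on a single RG step

Let $\tau=t-s$, $X=X_s$ and $\eta=e^{-2\tau/3}$.

**Lemma 5.1.** *For all $m'$ and $j$, and all $\tau$ larger than an absolute constant,*
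$$0\le X^{(1)}(f;y;x)\le C\eta\,\langle x-e^{-\tau}y\rangle^{-m'},\tag{5.1}$$
$$|X^{(j)}(f;y;x)|+|\nabla_xX^{(j)}(f;y;x)|\le C_\tau\big(\max_i\langle x_i-e^{-\tau}y\rangle\big)^{-m'},\tag{5.2}$$
$$\Omega_y(X)\le\Xi_y\,\Omega(f)^{1/8}\langle e^{-\tau}y\rangle^{1/2}.\tag{5.3}$$
*The random variables $\Xi_y$ do not depend on $f$, and each of their moments is bounded uniformly in $y$ and $\tau$. Only $C_\tau$ depends on $\tau$.*

*Proof.* The derivative $X^{(1)}$ solves a linear Volterra equation with coefficient $\bar W^{(2)}$. By (I3), it lies between zero and the solution obtained with $\bar W^{(2)}(0)$. In the variable $h$, the latter is convolution with
$$\Pi_{s,t}=\exp_*\Big(\int_s^tk_u*G_u\,du\Big),\tag{5.4}$$
where $G$ is averaged if there are two trajectories.

This is a multiple of a compound Poisson law, and its mass is at most $e^{(\alpha+C\epsilon)\tau}$. In units of $e^t$, a jump at time $u$ has $j$-th moment $O(e^{-j(t-u)})$, by (3.2). The normalized law thus has moments bounded uniformly in $\tau$. The operator $Z_{s,t}$ contributes a Gaussian of width comparable to one and the factor $e^{-(3-\Delta)\tau}$. Since $3-\Delta-\alpha=\Delta$, we obtain (5.1).

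The higher derivatives solve the same Volterra equation. Their sources are kernels $\bar W^{(i)}$, $i\ge3$, contracted with lower derivatives of $X$. The initial directions enter these contractions through the test functions $S_t\delta_{x_i}$. These and their $x_i$-gradients are bumps on every scale in $[e^s,e^t]$, with constants depending on $\tau$. Lemma 3.2, Gronwall's lemma and induction on $j$ give (5.2).

Next, $|\bar W^{(1)}(f)|\le\bar W^{(2)}(0)|f|$. Iterating (4.2) gives
$$|X(z)|\le C\eta\int\langle x-e^{-\tau}z\rangle^{-4}|f(x)|\,dx+\xi(z).$$
Here $\xi(z)$ is a positive linear combination of the variables $|n_u(z')|$, with bounded total weight. The $n_u(z')$ are Gaussian with bounded variance. By Jensen's inequality, $\xi(z)$ has uniformly bounded exponential moments.

For large $\tau$ the kernel in the first term has mass at most $\frac18$. Jensen's inequality then gives
$$e^{|X(z)|}\le Ce^{\xi(z)}\,\Omega_{e^{-\tau}z}(f)^{1/8}\le Ce^{\xi(z)}\,\Omega(f)^{1/8}\langle e^{-\tau}z\rangle^{1/2}.$$
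Integrate against $\langle z-y\rangle^{-4}$. This yields (5.3) with $\Xi_y=C\int e^{\xi(z)}\langle z-y\rangle^{-7/2}dz$. ∎

**Proposition 5.2.** *For every $M\ge2$ there are $N\ge9$, $m$, $\tau\ge1$, $\varrho$, $K$ and $C$, independent of $\epsilon$ and of the trajectories, with the following properties. The map $T=T_{t,t-\tau}$ is bounded on $\mathcal B_{\rm loc}$ and on $\mathcal B_{\rm inv}$, and*
$$\|TF\|\le e^{-M\tau}\|F\|+C\,|TF|_K.\tag{5.5}$$
*The set of all $TF$ with $\|F\|\le1$, taken over all $\epsilon$ and all trajectories, is totally bounded for each seminorm $|\cdot|_{K'}$.*

*Proof.* Take $N\ge\frac32(M+4)$, an integer $m\ge3N+M+1$, and $m'=m+5$. We treat the invariant case. The local case is the same, with an extra fixed point $x_0=y_0=0$ as the root.

Let $x_1=0$ and $d=\operatorname{diam}x$. By covariance,
$$|F^{(j)}(X;y)|\le\|F\|_j\,\Omega_{y_1}(X)\langle\operatorname{diam}y\rangle^{-m}.$$
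First consider the partition into singletons in (4.3). Use (5.1) and (5.3). For $d\ge1$, split the integral into two regions.

If $\operatorname{diam}y\le e^\tau d/2$, then $|x_i-e^{-\tau}y_i|\ge d/4$ for some $i$, and (5.1) supplies a factor $d^{-m-1}$. The integral over $y_1$ costs $Ce^{3\tau}$. The remaining integrals converge because $m>3N$. For $d<1$ the same estimate applies to the whole integral.

If $\operatorname{diam}y>e^\tau d/2$, the kernel of $F$ supplies $(e^\tau d)^{-m}$, and each of the $j$ integrals costs $Ce^{3\tau}$.

This term is therefore at most
$$C\eta^j\,\|F\|_j\,\Omega(f)^{1/8}\langle d\rangle^{-m}\Big[\frac{e^{3\tau}}{\langle d\rangle}+e^{(3j-m)\tau}\Big],\tag{5.6}$$
with $C$ independent of $\tau$.

By (5.2), the other partitions contribute at most $C_\tau\max_{i<j}\|F\|_i\,\Omega(f)\langle d\rangle^{-m}$. The $x$-gradient of the whole sum obeys this last bound with $i\le j$.

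Now choose the parameters in order.

1. Choose $\tau$ so large that $C\eta^Ne^{3\tau}$ and $Ce^{(3N-m)\tau}$ are small compared with $e^{-M\tau}$. This handles $j=N$.
2. Choose $K$ so large that, for $j<N$, (5.6) is at most $\frac12e^{-M\tau}\|F\|_j\,\Omega(f)\langle d\rangle^{-m}$ whenever $\Omega(f)>K$ or $d>K$.
3. Choose $\varrho$ so small that $C_\tau\varrho\le\frac12e^{-M\tau}$. This handles the other partitions.

The remaining values of $(j,f,x)$ are those measured by $|TF|_K$. This proves (5.5).

For the last claim, let $\|F\|\le1$ and $j<N$, and restrict to $\Omega\le K'$, $d\le K'$. The kernels $(TF)^{(j)}$ are uniformly bounded and Lipschitz in $x$. Their increments in $f$ have the form $\int\kappa\,(f-\tilde f)$ with
$$|\kappa(z)|+|\nabla\kappa(z)|\le C\langle z\rangle^{-m}.$$
Such $\kappa$ form a precompact subset of the dual of $\mathcal E$. The pseudometric they define is thus totally bounded on $\{\Omega\le K'\}$. The Arzelà–Ascoli theorem applies. ∎

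## 6. Fixed point and conformal invariance

### 6.1. Rigidity

Put $\hat g(t)=\ell^{4\Delta-9}u_4$. This is the integral of $|W_t^{(4)}(0;\cdot)|$ with one point fixed.

**Proposition 6.1.** *For $\epsilon$ small enough, the following hold.*

*(a) Two trajectories with the same $\hat g(0)$ coincide.*

*(b) Let $F_t=T_{t,s}F_s$ for all $s<t$, where $F_t\in\mathcal B_{\rm inv}$ is even in $f$ and $\sup_te^{-t}\|F_t\|<\infty$. Then $F=0$.*

*Proof.* Use Proposition 5.2 with $M=2$, and consider only times in $\tau\mathbb Z$. In case (a), let $F=W-\tilde W$ and $w(t)=e^{|t|/4}$. In case (b), let $w(t)=e^t$. Suppose that $F\ne0$ along a sequence $\epsilon_n\to0$.

Choose $t_n$ at which $\|F_t\|/w(t)$ is at least half its supremum, and put $F^n_t=F_{t_n+t}/\|F_{t_n}\|$. Then
$$\|F_t^n\|\le2w(t_n+t)/w(t_n).$$
Along a subsequence the right side converges to a function $w_\infty(t)\le2(e^{-t/4}+e^t)$. Either $\inf w_\infty=0$, or we are in case (a) with $t_n$ constant.

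By (5.5), $|F^n_0|_K\ge c>0$. By the total boundedness, we may assume that the kernels of order less than $N$ converge in every $|\cdot|_{K'}$, at every time. Call the limit $F^\infty$. It is not zero.

By (3.1), (3.3) and (3.7), the trajectories converge to the Gaussian measures with covariance $C_t$ at $\epsilon=0$. Their tilted cumulants converge too, by Lemma 3.2. Gronwall's lemma shows that the maps $X$ and their derivatives converge to those of the Gaussian flow, which is affine in $f$. The kernels of $F^n$ are equi-Lipschitz on sublevel sets of $\Omega$, and Lemma 5.1 provides domination. So (4.3) passes to the limit for $j<N$, and only the partition into singletons survives.

Apply (5.6) with $j=N-1$ and let $s\to-\infty$. Since $\frac23(N-1)>3+\frac14$, the kernel of order $N-1$ vanishes. Let $n$ be the largest order of a nonzero kernel. That kernel does not depend on $f$, so $n$ is even.

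For the Gaussian flow, (5.4) has Fourier transform $\hat C_t/\hat C_s$. Hence, on $\sum q_i=0$,
$$\hat F_t^{\infty,(n)}(\ell q)=\ell^{3-3n/4}\,v(q)\prod_ie^{-\ell^2|q_i|^2}\hat C_0(\ell q_i),$$
with $v$ independent of $t$. It follows that
$$|\nabla^jv(q)|\le C\ell^{3n/4-3+j}\,w_\infty(t)\qquad\text{for }\ell|q|\le1,\ j\le2 .$$
There are three cases.

- If $n\ge6$, letting $t\to-\infty$ gives $v=0$.
- If $n=4$, the same limit gives $\nabla v=0$. The constant $v$ vanishes if $\inf w_\infty=0$. Otherwise it vanishes by the hypothesis on $\hat g(0)$.
- If $n=2$, the same limit gives $\nabla^2v=0$. Since $v$ is even, it is constant. Letting $t\to+\infty$ at $q=0$ gives $v=0$.

Each case contradicts the choice of $n$. Finally, the cumulants of $\psi_t$ determine $\nu_t$, so $F=0$ gives (a). ∎

### 6.2. The fixed point

**Proposition 6.2.** *Every trajectory is $O(3)$ invariant and satisfies $W_t(h_\ell)=W_0(h)$.*

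*Proof.* The first claim follows from Proposition 6.1(a). Suppose that $\hat g$ is constant on an interval. The same proposition, applied to the trajectory and its dilates, gives invariance under small dilations, hence under all.

The function $\hat g$ of the lattice model is bounded and Lipschitz. Let $\hat g_-$ and $\hat g_+$ be its lower and upper limits, and let $\hat g_-<a<\hat g_+$. Consider the first returns to the level $a$ after visits near $\hat g_+$, and after visits near $\hat g_-$. We obtain $s_0>0$ and two sequences of times at which $\hat g=a$. During the preceding time $s_0$, we have $\hat g\ge a$ along the first sequence and $\hat g\le a$ along the second.

The two limit trajectories coincide, by Proposition 6.1(a). Their $\hat g$ is therefore constant on $[-s_0,0]$, and they are scale invariant. By (a) again, so is any trajectory on which $\hat g$ takes a value in $(\hat g_-,\hat g_+)$. On any other trajectory $\hat g$ is constant by continuity. ∎

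We can now remove the cutoff. Express cumulants through moments and use (I1). For a test function $v\ge0$ this gives
$$|U_{j+1}(v,\dots,v,y)|\le C\,(G_t*v)(y),\tag{6.1}$$
with $C$ depending on $j$ and on $G_t(v,v)$. Then (2.2) yields, for $t\ge0$,
$$0\le\partial_t|U_n|(v,\dots,v)\le C\|k_t\|_\infty\chi^2\le C\ell^{\alpha-3}.$$
The case $n=2$ comes first and bounds $G_t(v,v)$ uniformly in $t$.

These estimates also hold uniformly for the rescaled lattice models. So $\nu=\lim_{t\to\infty}\nu_t$ exists, and it is the limit of the rescaled lattice model at $t=\infty$ along the same subsequence. The rescaled lattice fields are tight, and every limit point arises in this way.

We write $\mathbb E$ for the expectation under $\nu$. By Proposition 6.2, $\nu$ is Euclidean and scale invariant. Its covariance is a nonzero, invariant, homogeneous measure, so it equals $c|x-y|^{-2\Delta}$. By (I1), the moments of $\nu$ are functions, bounded by the Gaussian ones. In particular,
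$$\|\phi(v)\|_p\le C_p(\|v\|_1+\|v\|_\infty).\tag{6.2}$$

### 6.3. Conformal invariance

A Möbius map $\mathsf m$ acts on test functions by $v\mapsto|\mathrm{Jac}\,\mathsf m|^{1-\Delta/3}\,v\circ\mathsf m$. From now on we allow all images of $C_c^\infty$ functions under such maps. They are smooth, and all their derivatives lie in $L^1\cap L^\infty$.

**Proposition 6.3.** *The law $\nu$ is Möbius invariant and reflection positive.*

*Proof.* Let $\xi$ be a conformal Killing field. Put
$$\omega=\tfrac13\operatorname{div}\xi,\qquad L=\xi\cdot\nabla+(3-\Delta)\omega,\qquad\bar\omega(y,z)=\tfrac12(\omega(y)+\omega(z)).$$
We have $(\xi(y)-\xi(z))\cdot(y-z)=\bar\omega|y-z|^2$. Since $k_t$ is radial, this implies
$$(L_y+L_z)\,k_t(y-z)=-\bar\omega\,\partial_tk_t(y-z).\tag{6.3}$$
Define the Ward functional, modulo constants, by
$$F^\xi_t(h)=dW_t(h)[Lh]-Q_{\bar\omega k_t}(W_t)(h).$$

We claim that it solves (4.1). Let $\mathcal A_k=\frac12\iint k\,\delta^2/\delta h\,\delta h$, and let $\mathcal L$ be differentiation in the direction $Lh$. The operators $\mathcal A_k$ commute with one another, and $[\mathcal A_k,\mathcal L]=\mathcal A_{(L_y+L_z)k}$. By (6.3), $(\mathcal L-\mathcal A_{\bar\omega k_t})e^{W_t}$ solves the same linear equation $\partial_t=\mathcal A_{k_t}$ as $e^{W_t}$. Dividing by $e^{W_t}$ gives (4.1).

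In this computation only terms independent of $h$ diverge. After division by $e^{W_t}$ and one differentiation in $h$, each step rearranges integrals of cumulants that converge absolutely by Lemma 3.2.

By Proposition 6.2, $F^\xi=0$ for translations, rotations and dilations. Now let $\xi(x)=2(a\cdot x)x-|x|^2a$. A translate of $\xi$ differs from $\xi$ by a combination of the previous fields, so $F^\xi$ is translation invariant.

The function $LS_0\delta_x$ is $\langle x\rangle^2$ times a bump at $x$. Lemma 3.2 therefore gives $F_0^\xi\in\mathcal B_{\rm inv}$. Scale invariance gives $\|F^\xi_t\|=e^t\|F^\xi_0\|$. By Proposition 6.1(b), $F^\xi=0$.

Convolution with $p_1$ is injective on tempered distributions, so the Taylor coefficients of $F^\xi$ at $h=0$ vanish on all $v\in C_c^\infty$. Thus
$$nU_n(Lv,v,\dots,v)=\tfrac12\iint\bar\omega\,k_t(y-z)\,\langle\phi(y)\phi(z);\phi(v);\dots;\phi(v)\rangle_t\,dy\,dz .$$
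Bound the integrand by the tree term of (2.2), and use (6.1) and (3.2). The right side is $O(\ell^{1-3-\alpha}\chi^2)=O(\ell^{\alpha-2})$, which tends to zero.

Hence the moments of $\nu$ are infinitesimally invariant under $\xi$. Almost every configuration of points avoids infinity under the flow of $\xi$. The moments are functions, so they are covariant under that flow. These flows, similarities and reflections generate the Möbius group.

Finally, the lattice model with couplings $|x|^{-3-\alpha}$ is reflection positive with respect to the plane $x_1=\frac12$ [FILS]. This property passes to the limit. ∎

## 7. The anomalous dimension of $\phi^2$

Let $\mathbb B$ be the open unit ball and $\vartheta$ the inversion in its boundary. For a polynomial $A$ in the field, $A_r$ and $\vartheta A$ are defined by acting on its test functions. Fix a radial function $v\ge0$ in $C_c^\infty(\mathbb B)$, equal to one near the origin.

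**Proposition 7.1.** *For $A=\phi(v)^2$, as $r\to0$,*
$$\frac{\log\operatorname{Cov}(A_r,\vartheta A)}{\log r}=2\Delta+\frac\epsilon3+O(\epsilon^{3/2})+o(1).$$

*Proof.* On our trajectory $g$ is constant. Let
$$V_n(x_1,\dots,x_n)=\langle A;\phi(x_1);\dots;\phi(x_n)\rangle_t .$$
By (I2), $V_n$ has the sign $(-1)^{n/2-1}$. In the linearization of (2.2), the loop term therefore again has the favorable sign.

*The exponent at finite range.* Put $\bar V_n=\ell^{-n\Delta}\chi^{-n}\int|V_n|$. Then
$$\bar V_2'=(-2\Delta+O(g))\bar V_2+O(\bar V_4),\qquad\bar V_4'\le(-4\Delta+Cg)\bar V_4+Cg\bar V_2,$$
$$\bar V_6'\le(-6\Delta+Cg)\bar V_6+Cg\bar V_4+Cg^2\bar V_2 .$$
At $t=0$ we have $\bar V_2\asymp1$, $\bar V_4=O(g)$ and $\bar V_6=O(g^2)$, by the tree bound and (3.1). The ratio argument of Lemma 3.1 gives, for all $t\ge0$,
$$\bar V_4=O(g\bar V_2),\qquad\bar V_6=O(g^2\bar V_2).$$
It also bounds the normalized second moment of $V_2$ by $C\ell^2$.

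Thus $\hat V_2(q)/\hat V_2(0)$ satisfies (3.5). For $t\ge2\log(1/g)$, the argument following (3.5) gives
$$\hat V_2(q_1,q_2)/\hat V_2(0,0)=\hat C_0(\ell q_1)\hat C_0(\ell q_2)+O(g^{1/2}).\tag{7.1}$$

At total momentum zero, the source in the equation for $\hat V_4$ is $\sum_i\hat U_4(q)\,\hat k(q_i)\hat V_2(q_i,-q_i)$. Insert (3.3) and (7.1), and apply Duhamel's formula as for $\hat U_6$. The errors are now damped at the relative rate $2\Delta-O(g)$. For $t\ge4\log(1/g)$,
$$\hat V_4=-\gamma\,\frac{\hat V_2(0)}{\chi^2}\Big[\prod_i\hat C(q_i)\sum_i\hat C(q_i)+O(g^{1/2}\ell^{5\alpha})\Big].$$
Evaluate at $(0,0,q,-q)$ and use (3.6). Up to $O(g^{3/2})$,
$$\frac{\bar V_2'}{\bar V_2}=-2\Delta+\frac{2\Lambda_2}\chi-\gamma\int_q\hat k\hat C^2\,(\hat C(0)+\hat C)=-2\Delta-bg .$$
By (3.7), $bg=\epsilon/3+O(\epsilon^{3/2})$.

*Removing the cutoff.* Now let $V_n^t$ denote the kernels for $A_r$, with $r$ small. By scale invariance, the mass $\mathcal V$ of $V^0_2$ is comparable to the previous $\bar V_2$ at time $\log(1/r)$. Moreover $\int|V_4^0|\le Cg\mathcal V$, and (7.1) holds for $V_2^0$ with $\ell=1$.

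Put $e=\vartheta v$ and $w(t)=V_2^t(e,e)$. Then $w(\infty)=\operatorname{Cov}(A_r,\vartheta A)$, and it suffices to prove $w(\infty)\asymp\mathcal V$. Since $C_0\ge\int_{-1}^0C_s*k_s*C_s\,ds$, (7.1) gives $w(0)\ge c\mathcal V$.

Let $\Pi_t=\Pi_{0,t}$ be as in (5.4), $\Gamma_t=\Pi_t*k_t*\Pi_t$, and $\Gamma_{\le t}=\int_0^t\Gamma_s\,ds$. The mass of $\Pi_t$ is at most $\ell^{\alpha+Cg}$, and $\Pi_te=e+\int_0^tk_s*G_s*\Pi_se\,ds$. Young's inequality gives
$$\|\Gamma_t\|_\infty\le Ce^{-t},\qquad\|\Pi_te\|_\infty+\|\Gamma_{\le t}\|_\infty\le C,\qquad\|\Pi_te\|_2+\|\Gamma_{\le t}\|_2\le Ce^{t/10}.$$
Dropping the loop terms in the flow from time zero, we find
$$V_2^t\le\Pi_t^{\otimes2}V_2^0,\qquad|U_4^t|\le\Pi_t^{\otimes4}|U_4^0|,\qquad|V_4^t|\le\Pi_t^{\otimes4}\Big(|V_4^0|+\sum|U_4^0|\,\Gamma_{\le t}\,V_2^0\Big).$$
In the last sum, $\Gamma_{\le t}$ joins one leg of $U_4^0$ to one leg of $V_2^0$. The first inequality gives $w(\infty)\le C\mathcal V$.

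For the lower bound, use
$$w'\ge-\tfrac12\iint k_t(y-z)\,|V_4^t|(e,e,y,z)\,dy\,dz .$$
Insert the third inequality, and bound the resulting line $\Gamma_t$ by its supremum. In each term of the sum, $U_4^0$ carries the line $\Gamma_{\le t}$ and at least one factor $\Pi_te$. Bound these two in $L^2$ and the rest in $L^\infty$. This gives $w'\ge-Cg\mathcal Ve^{-4t/5}$, and so $w(\infty)\ge(c-Cg)\mathcal V$. ∎

## 8. The operator product expansion

Let $\mathcal P$ be the space of real polynomials in the fields $\phi(v)$ with $v\in C^\infty_c(\mathbb B)$. A Möbius map carries $\mathbb B$ onto a half-space. By Proposition 6.3, the form
$$(A,A')=\mathbb E[\vartheta A\cdot A']$$
is therefore positive semidefinite. Let $\mathcal H$ be the associated Hilbert space. Note that $\|A\|_{\mathcal H}\le\|A\|_2$.

For $0<r\le1$, the maps $A\mapsto A_r$ form a symmetric semigroup which preserves the $L^2$ norm. By the usual Osterwalder–Schrader argument [GJ], they act on $\mathcal H$ as $r^D$, with $D\ge0$ self-adjoint. We write $\mathrm{Pr}$ for the spectral projections of $D$. We write $A_{x,r}$ for the image of $A$ under $y\mapsto x+ry$.

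**Theorem 8.1 (The main theorem).** *There is $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$, for $\lambda>0$ small enough, and for $\mu=\mu(\lambda)$, the fields $v\mapsto\phi(v_R)$ of the lattice model at $t=\infty$ are tight as $R\to\infty$. Every limit point $\nu$ is Möbius invariant and reflection positive, and has the following properties.*

1. *$D$ has discrete spectrum with finite multiplicities. Its kernel consists of the constants.*

2. *Every eigenvector $\Psi$ defines a nonzero local field $\mathcal O_\Psi(x)$. These fields have smooth, symmetric correlation functions at distinct points, which are multilinear in the $\Psi$'s. Every field is a finite sum of derivatives of primary fields. The correlations of primary fields are Möbius covariant, and $\phi$ is a primary field.*

3. *Let $(\Psi_a)$ be an orthonormal eigenbasis, with dimensions $\Delta_a$ and fields $\mathcal O_a$. For any fields $\mathcal O_1,\dots,\mathcal O_k$ there are functions $C_a(x_1,\dots,x_k)$, homogeneous of degree $\Delta_a-\sum_i\Delta_i$, with the following property. Let $Y$ be any product of fields at distinct points $y_j$, and suppose that*
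$$r_0=\frac{\max_i|x_i-x|}{\min_j|y_j-x|}<1 .$$
*Then*
$$\big\langle\mathcal O_1(x_1)\cdots\mathcal O_k(x_k)\,Y\big\rangle=\sum_aC_a(x_1-x,\dots,x_k-x)\,\big\langle\mathcal O_a(x)\,Y\big\rangle .$$
*The series converges absolutely. For every $r>r_0$, the terms with $\Delta_a>L$ contribute $O(r^L)$.*

*Proof.* Tightness, invariance and positivity were proved in Section 6. In the rest of this proof, constants may depend on $\epsilon$ and on the observables.

**Decay modulo a finite dimensional space.** Fix $M\ge2$, and let $T=T_{\tau,0}$ act on $\mathcal B_{\rm loc}$ as in Proposition 5.2. Cover a set of diameter $d$ by finitely many pieces whose images are small for $|\cdot|_K$. By (5.5), these images have diameter at most $e^{-M\tau}d+o(1)$. So $T$ multiplies the Kuratowski measure of noncompactness by at most $e^{-M\tau}$.

By Nussbaum's theorem [Nu], this number bounds the essential spectral radius of $T$. Hence $\|T^nF\|\le C_F\,e^{-(M-1)n\tau}$ on a subspace of finite codimension.

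For $A\in\mathcal P$, let $F^A(f)=\langle A\rangle_{0,S_0f}$. By Lemma 4.1 and scale invariance, $T^nF^A=F^{A_s}$ with $s=e^{-n\tau}$. Thus there is a subspace $\mathcal P_M\subset\mathcal P$ of finite codimension on which
$$\|F^{A_s}\|\le Cs^{M-1},\qquad s\in e^{-\tau\mathbb N}.\tag{8.1}$$

**Passage to the critical measure.** Write $\int_0^\infty k_t\,dt=H\Upsilon H$. The kernel $\Upsilon$ is smooth, positive and integrable, and $\hat\Upsilon>0$. Let $\phi$ have law $\nu$, and put
$$f=\Upsilon*\psi_0+\zeta ,$$
where $\zeta$ is an independent centered Gaussian field with covariance $\Upsilon$. We claim that
$$\mathbb E[A\mid f]=F^A(f).\tag{8.2}$$

In a finite rescaled lattice, the measure at $t=\infty$ is the one at $t=0$ tilted by $\exp\frac12(\psi_0,\Upsilon\psi_0)$. The joint law of $(\phi,f)$ is then proportional to $e^{\psi_0(f)}$ times the product of the measure at $t=0$ and the law of $\zeta$. This gives (8.2) there.

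The variances of $f(x)$ and $\nabla f(x)$ are bounded, so the laws of $f$ are tight in $\mathcal E$. By Lemma 3.2, the functionals $F^A$ converge pointwise, are equi-Lipschitz on bounded sets, and grow polynomially. Hence (8.2) survives the limits. By (I1), $\mathbb E\,\Omega(f)^2<\infty$, and therefore
$$\|\mathbb E[A\mid f]\|_2\le C\|F^A\| .$$

Let $e_1,\dots,e_j$ be Schwartz limits or convolutions of test functions, with bounded Fourier transforms supported in $|q|\le1$. Put $\tilde e_i=(H\Upsilon)^{-1}e_i$. Then
$$f(\tilde e_i)=\phi(e_i)+\zeta(\tilde e_i),$$
where the left side is defined as an $L^2$ limit, and the noise has variance at most $C\|e_i\|_2^2$. Wick order the product $\prod f(\tilde e_i)$ with respect to the noise. Its conditional expectation given $\phi$ is $\prod\phi(e_i)$. Consequently,
$$\Big|\mathbb E\Big[A\prod_i\phi(e_i)\Big]\Big|\le C\,\|F^A\|\prod_i\big(\|\phi(e_i)\|_{2j}+\|e_i\|_2\big).\tag{8.3}$$

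**Discreteness.** Let $A\in\mathcal P_M$ and $s\in e^{-\tau\mathbb N}$. By scale invariance,
$$(A,s^{2D}A)=\mathbb E\big[A_s\,(\vartheta A)_{1/s}\big].$$
Convolve each test function of $\vartheta A$ with a Schwartz function whose Fourier transform equals one on $|q|\le1/(2s)$ and vanishes for $|q|\ge1/s$. By (6.2), the error is smaller than every power of $s$.

After dilation by $1/s$, the new test functions have Fourier support in $|q|\le1$ and bounded $L^2$ norms. So (8.3) and (8.1) give
$$(A,s^{2D}A)\le Cs^{M-1}.$$
The spectral measure of $A$ is positive. It must therefore vanish on $[0,(M-1)/2)$.

The spectral projection on this interval thus annihilates a subspace of finite codimension in the dense space $\mathcal P$. It has finite rank. As $M$ is arbitrary, the spectrum is discrete with finite multiplicities.

The first bound of Lemma 3.2 also holds for $\nu$. The covariance of $\phi(|v|_r)$ with a fixed field tends to zero as $r\to0$. Hence $(A',r^DA)\to\mathbb E[A']\,\mathbb E[A]$, which identifies the kernel of $D$. This proves (1).

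**The fields.** Suppose that the test functions of a polynomial $Y$ are supported outside the closed ball of center $x$ and radius $\varsigma$. The Cauchy–Schwarz inequality in $\mathcal H$ gives
$$|\mathbb E[A_{x,r}Y]|\le\|(r/\varsigma)^DA\|_{\mathcal H}\,\|Y\|_2,\qquad r\le\varsigma.\tag{8.4}$$
Let $\Psi$ be an eigenvector of dimension less than $M$. By (1) and density, there is $A\in\mathcal P$ with $\mathrm{Pr}_{\le M}A=\Psi$. We call it an *$M$-approximant* of $\Psi$.

Given eigenvectors $\Psi_i$ of dimensions $\Delta_i$, distinct points $x_i$, and $M>2\sum\Delta_i$, choose $M$-approximants $A^i$ and put
$$V(r)=\prod_ir^{-\Delta_i}A^i_{x_i,r}.$$
For $r/2\le r'\le r$, the vector $(r'/r)^{-\Delta_i}A^i_{r'/r}-A^i$ has no spectral component in $[0,M]$. Replace $r$ by $r'$ in one factor at a time. Use (8.4) for that factor and Hölder's inequality for the others. This gives
$$|\mathbb EV(r)-\mathbb EV(r')|\le Cr^{M-\sum\Delta_i}.$$
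So the limit
$$\langle\mathcal O_{\Psi_1}(x_1)\cdots\mathcal O_{\Psi_k}(x_k)\rangle=\lim_{r\to0}\mathbb EV(r)$$
exists, locally uniformly in the points. The same estimate shows that it does not depend on the approximants. It is symmetric and multilinear.

Next, let $P_iA=\partial_{x_i}A_{x,1}|_{x=0}$ and $K_i=-\vartheta P_i\vartheta$. The $K_i$ are the special conformal generators. We have
$$(A',r^DP_iA)=r\,(K_iA',r^DA).$$
Compare powers of $r$. We find that $\mathrm{Pr}_{\beta+1}P_iA$ depends only on $\mathrm{Pr}_\beta A$. Thus $P_i$ maps the eigenspace for $\beta$ into the one for $\beta+1$, and $K_i$ is its adjoint. Both operators send approximants to approximants, with $M$ shifted by one.

Since $\partial_{x_i}A_{x,r}=r^{-1}(P_iA)_{x,r}$, we obtain $\partial_i\mathcal O_\Psi=\mathcal O_{P_i\Psi}$. In particular the correlations are smooth.

Call $\Psi$ *primary* if $K_i\Psi=0$ for all $i$. Each eigenspace is the sum of its primary vectors and of the ranges of the $P_i$. By induction on the dimension, every field is a finite sum of derivatives of primaries.

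A conformal Killing field $\xi$ acts on $A_{x,r}$ as the field $r^{-1}\xi(x+ry)$ acts on $A$. The latter is the sum of three parts: a translation with coefficient $r^{-1}$, a dilation and rotation, and a special conformal generator with coefficient $r$. For a primary, the last part approximates the zero vector and drops out as $r\to0$. The invariance of $\nu$ then becomes the usual Ward identity for primary fields, which integrates to Möbius covariance.

To identify $\phi$, note that
$$(\phi(v'),r^D\phi(v))=c\,r^\Delta\iint v'(x)v(y)\,\big(1-2r\,x\cdot y+r^2|x|^2|y|^2\big)^{-\Delta}dx\,dy .$$
Suppose that $\int v=1$ and that the moments of $v$ of orders $1$ to $M$ vanish. Then $\phi(v)$ is an $M$-approximant of a vector of dimension $\Delta$ which does not depend on $v$. This vector is primary because $\Delta<1$. Also $r^{-\Delta}\phi(v)_{x,r}$ is a mollification of $\phi$ at $x$. So the correlations of this field are the moments of $\nu$.

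**The expansion.** Suppose that all the $x_i$ lie in $\mathbb B$. Apply the same replacement argument to $\mathbb E[\vartheta(V(r)-V(r'))\cdot(V(r)-V(r'))]$. It gives
$$\|V(r)-V(r')\|_{\mathcal H}^2\le Cr^{M-2\sum\Delta_i}.$$
Thus $V(r)$ converges in $\mathcal H$ to a vector $V(x_1,\dots,x_k)$, and
$$V(rx_1,\dots,rx_k)=r^{D-\sum\Delta_i}\,V(x_1,\dots,x_k).\tag{8.5}$$
For a single field at the origin, this vector is $\Psi$ itself.

If the points of $Y$ lie outside the closed unit ball, the same estimate shows that the inverted approximants of $Y$ converge to a vector $\tilde Y\in\mathcal H$. Hence
$$\langle\mathcal O_1(x_1)\cdots\mathcal O_k(x_k)Y\rangle=(\tilde Y,V(x_1,\dots,x_k)),\qquad\langle\mathcal O_a(0)Y\rangle=(\tilde Y,\Psi_a).$$
Put $C_a=(\Psi_a,V(x_1,\dots,x_k))$, and extend it by homogeneity using (8.5). Parseval's identity is then the expansion in (3), and it converges absolutely. The bound on the tail follows from (8.5). A translation and a dilation reduce the general configuration to this one.

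Finally, the moments of $\nu$ are locally integrable functions. So every monomial of $\mathcal P$ is an $L^2$ limit of sums of monomials of the same degree whose test functions have disjoint supports. These are integrals of the vectors $V(x_1,\dots,x_k)$ for the field $\phi$. Such vectors therefore span a dense subspace. The same is then true of the vectors $\tilde Y$, and $\mathcal O_\Psi\ne0$ whenever $\Psi\ne0$. This proves (2) and (3). ∎

The correlation functions are symmetric, so the expansions obtained from different groupings of the points agree wherever both apply. This is the crossing symmetry on which the bootstrap equations rest.

**Corollary 8.2.** *The smallest positive dimension in the OPE of $\phi$ with itself is*
$$\Delta_{\phi^2}=2\Delta+\frac\epsilon3+O(\epsilon^{3/2}).$$
*It is attained by a scalar primary field. In particular $\nu$ is not Gaussian.*

*Proof.* Let $A=\phi(v)^2$ be as in Section 7. Then
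$$\operatorname{Cov}(A_r,\vartheta A)=\sum_{\beta>0}r^\beta\|\mathrm{Pr}_\beta A\|^2 .$$
Let $\Delta_{\phi^2}$ be the first $\beta$ that contributes. Proposition 7.1 gives its value.

For any $v'\in C_c^\infty(\mathbb B)$, we have $|v'|_s\le Cv$ for some $s>0$. By the positivity of covariances in (I1), no vector $\phi(v')\phi(v'')$ has spectrum in $(0,\Delta_{\phi^2})$. These vectors span the same closed subspace as the vectors $V(x_1,x_2)$ for $\phi$. This proves the first claim.

The vector $\mathrm{Pr}_{\Delta_{\phi^2}}A$ is $O(3)$ invariant because $v$ is radial. Its image under $K_i$ is $\mathrm{Pr}_{\Delta_{\phi^2}-1}K_iA$. This vanishes, because $K_iA$ is bilinear in $\phi$ and $0<\Delta_{\phi^2}-1<\Delta_{\phi^2}$.

For a Gaussian field the exponent in Proposition 7.1 would be exactly $2\Delta$. ∎

## 9. Suggestions for future work

**1)** By Proposition 6.1, a limit point is determined by the single number $\hat g$. We have not excluded an interval of fixed points of length $O(\epsilon^{3/2})$. A Lipschitz bound on the remainder in (3.4) would do so, and would give convergence without subsequences.

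**2)** Our proof does not count the fields. Following the dependence of Proposition 5.2 on $M$ might show that $r^D$ is trace class. One would also like to compare its trace with the Gaussian one.

**3)** The discreteness argument uses the smallness of $\epsilon$ through the contraction in (5.1). It would be valuable to reach the whole long range regime, and Ising spins.

**4)** Along the trajectory of [A1] there is no dilatation operator. One can still ask for an OPE whose coefficients interpolate between the Gaussian ones and those constructed here.
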